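\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, amsfonts, mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textnormal{(\alph*)}}
\setlist[enumerate]{topsep=4pt, itemsep=3pt}
\usepackage{dsfont}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tB}{\widetilde{\mathfrak{B}}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fR}{\mathfrak{R}}
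\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\sa}{\textnormal{sa}}
\newcommand{\vnt}{\mathbin{\overline{\otimes}}}

\title[On the Existence of Type II Representations]{On the Existence of Type II Representations of Nonseparable $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, assuming Jensen's diamond principle, that there is a unital, simple, nuclear, purely infinite $C^*$-algebra each of whose representations is a direct sum of irreducible representations and representations of type III. This algebra is not of type I and has no representation of type II, so the type II part of Glimm's theorem cannot be extended to nonseparable algebras in ZFC. A family of pure states parametrized by the pure states of a UHF algebra is excised by a decreasing sequence of projections, and is then deformed by an infinite product of unitaries supported under these projections. Adjoining the infinite product to the algebra turns a prescribed type II representation into one of type III. Finally, we compare this with the situation under Martin's axiom, and conclude that the existence of type II representations is independent of ZFC for infinite-dimensional, unital, simple $C^*$-algebras of density $\aleph_1$ that act irreducibly on a separable Hilbert space.
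\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper takes up a question left open by Glimm's theorem \cite{Glimm61}. That theorem says that a separable $C^*$-algebra which is not of type I has factor representations of type II, factor representations of type III, and inequivalent irreducible representations with the same kernel. Sakai showed that the second conclusion holds without separability \cite{Sakai66}. The third does not: Akemann and Weaver constructed a counterexample to Naimark's problem from Jensen's diamond principle $\diamondsuit$ \cite{AkemannWeaver}, and a recent preprint of Tanaka gives one in ZFC \cite{Tanaka}. What remains is the question whether \textit{every $C^*$-algebra that is not of type I has a representation of type II}; see \cite[\S4.6]{SakaiBook} and \cite[\S IV.1.5]{Blackadar} for background. Anderson and Bunce obtained a positive answer for the Calkin algebra under the continuum hypothesis \cite{AndersonBunce}. As far as we know, the general question has been open since Sakai's work in the 1960s.

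Our main result, Theorem \ref{thm:main}, answers the question negatively under $\diamondsuit$. We construct a unital, simple, nuclear, purely infinite $C^*$-algebra of density character $\aleph_1$ such that \textit{every representation is a direct sum of representations on separable Hilbert spaces, each of which is irreducible or of type III}. Some hypothesis beyond ZFC is needed for this statement. Indeed, Theorem \ref{thm:MA} shows that no such algebra exists under Martin's axiom and the negation of the continuum hypothesis. We do not know whether ZFC alone yields a counterexample once the restrictions on the size of the algebra and of its irreducible representations are dropped.

The idea comes from the proof by Spiegel and Pflaum that the pure state space of a nonelementary, simple, separable, real rank zero $C^*$-algebra $\fB$ is weakly contractible \cite{SpiegelPflaum}. They take projections $P_1 \geq P_2 \geq \cdots$ excising a pure state and move a whole family of pure states under each $P_n$ in turn. Each move is made by unitaries that act only in the corner reached by the previous move. The products of these unitaries need not converge in norm, but excision forces the deformed family to converge in the weak* topology \cite[Thm.~5.5]{SpiegelPflaum}. In this way inner automorphisms accomplish, in the limit, something that no inner automorphism can do.

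We use the same iteration with a different endpoint. Suppose the compressions $P_nBP_n$ are asymptotically not scalars, but matrices of growing size. If $Q = \inf_n P_n \in \fB^{**}$, then $Q\fB Q$ generates a UHF algebra $\fC$, and the pure states of $\fB$ that evaluate to one on every $P_n$ form a family parametrized by the pure states of $\fC$. Given $\theta \in \Aut(\fC)$, an infinite product $V$ of unitaries in the corners $P_n\fB P_n$ deforms this family into its reparametrization by $\theta$. Now adjoin $V$ to $\fB$ as a new element. In a representation where $Q$ vanishes, the product converges strongly and nothing changes. Under $Q$, the algebra $\fC$ is replaced by its crossed product by $\theta$. If $\theta$ scales the trace in a type II$_\infty$ representation of $\fC$, then the corresponding representation of the crossed product has type III.

Two difficulties have to be overcome. First, the projections must be placed so that $Q$ is large in a given type II representation and vanishes in countably many representations that we wish to protect. This is done in Theorem \ref{thm:tower}. Second, a representation of $\fB$ has many extensions to the larger algebra, and not all of them have type III. We show in Lemma \ref{lem:twist} that there is only one possibility for an extension to which the commutant lifts. By Lemma \ref{lem:reflection}, commutants do lift at a closed unbounded set of stages in a construction of length $\omega_1$, and $\diamondsuit$ predicts the representation at one of these stages.

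We collect the results we quote in Section \ref{sec:background}. In Section \ref{sec:excision} we construct the excising projections, and in Section \ref{sec:deformation} we carry out the iterated deformation and adjoin its endpoint. In Section \ref{sec:diamond} we apply $\diamondsuit$ to prove the main result. Section \ref{sec:MA} treats Martin's axiom, and the appendix proves a version of a theorem of Powers for non-factors.

Several ingredients of the proof have earlier sources. Excision is due to Akemann, Anderson, and Pedersen \cite{AAP}, and nested matrix algebras of the kind we use go back to Glimm \cite{Glimm61}. Our families are regular enough that matrix units supply the unitaries, so the selection theorems used in \cite{SpiegelPflaum} are not needed. Tanaka \cite{Tanaka} builds new generators from the shells between projections excising single pure states and controls arbitrary representations through the resulting relations; Theorem \ref{thm:extension} follows this idea. The scheme of predicting states with $\diamondsuit$ while preserving countably many unique extensions is that of Akemann and Weaver \cite{AkemannWeaver}. Finally, Lemma \ref{lem:one_step} is a form of the Rokhlin tower argument familiar for Cuntz algebras \cite{Rordam93,WinterZacharias}.

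\subsection*{Notation and Conventions}

Representations of unital $C^*$-algebras are unital, and the type of a representation $\pi$ of $\fA$ is the type of $\pi(\fA)''$. We use the same symbol for a representation or functional and for its normal extension to the bidual. If $\fB \subset \fA$, we regard $\fB^{**}$ as a subalgebra of $\fA^{**}$. The GNS representation of a state $\varphi$ is written $(\cH_\varphi,\pi_\varphi)$. Inner products are conjugate-linear in the first argument.

A \textit{matrix subalgebra} is a $*$-subalgebra isomorphic to $M_d(\bbC)$ for some $d \geq 1$. Its unit need not be $\1$, and its normalized trace is denoted by $\tr$. We count matrix algebras among the UHF algebras. We abbreviate ``unital completely positive'' to u.c.p., and $\fR$ denotes the hyperfinite II$_1$ factor.

\section{Kirchberg Algebras, Commutants, and Jensen's Diamond}
\label{sec:background}

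We review the facts on which the construction rests. A unital $C^*$-algebra $\fB \neq \bbC$ is simple and purely infinite if and only if for each nonzero positive $B \in \fB$ there is $X \in \fB$ with $X^*BX = \1$. By a \textit{Kirchberg algebra} we mean a unital, separable, nuclear, simple, purely infinite $C^*$-algebra. This class contains the Cuntz algebras $\cO_2$ and $\cO_\infty$. It is closed under passing to nonzero corners and to inductive limits of sequences with unital connecting maps. A reference for these facts and for the next theorem is \cite{RordamBook}.

\begin{thm}[{\cite{Zhang,Cuntz,KirchbergPhillips,Rordam93}}]\label{thm:kirchberg}
Let $\fB$ be a Kirchberg algebra.
\begin{enumerate}
\item\label{ite:rr0} $\fB$ has real rank zero.
\item\label{ite:K0} If $E \in \fB$ is a nonzero projection with $[E] = 0$ in $K_0(\fB)$, then $E\fB E$ contains a unital copy of $\cO_2$. All nonzero projections in $\cO_2$ are equivalent.
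\item\label{ite:absorb} $\fB \otimes \cO_2 \cong \cO_2$ and $\fB \otimes \bigotimes_{n \in \bbN}\cO_\infty \cong \fB$.
\item\label{ite:approx_inner} Every unital endomorphism of $\cO_2$ is approximately inner.
\end{enumerate}
\end{thm}

For von Neumann algebras we refer to \cite{Takesaki}. A $C^*$-algebra is nuclear if and only if its bidual is injective. If $E$ is a projection with central support $\1$ in a von Neumann algebra $\fM$, then $\fM$ is injective, respectively of type III, if and only if $E\fM E$ is. We will recognize commutants by the following criterion of Rieffel and van Daele.

\begin{thm}[{\cite{RieffelVanDaele}}]\label{thm:RvD}
Let $\fM$ and $\fD$ be commuting unital $*$-subalgebras of $\B(\cH)$ and let $\Omega$ be a cyclic vector for $\fM$. Then $\fD$ is weakly dense in $\fM'$ if and only if $\fM_\sa\Omega + i\fD_\sa\Omega$ is dense in $\cH$.
\end{thm}

\begin{defn}
An automorphism $\Theta$ of a von Neumann algebra $\fM$ is \textit{free} if for every integer $n \neq 0$, the only $T \in \fM$ satisfying $TX = \Theta^n(X)T$ for all $X \in \fM$ is $T = 0$.
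\end{defn}

Composing $\Theta$ with an inner automorphism affects neither freeness nor the isomorphism class of $\fM \rtimes_\Theta \bbZ$.

\begin{lem}\label{lem:scaling}
Let $\fM$ be an injective von Neumann algebra with separable predual that is semifinite, is not finite, and has no minimal projections. Then $\fM$ has a nonzero properly infinite direct summand $\fM_0$ with a free automorphism $\Theta$ such that $\fM_0 \rtimes_\Theta \bbZ$ is of type III.
\end{lem}

\begin{proof}
There is a nonzero summand $\fM_0$ of type II$_\infty$ or of type I$_\infty$. Let $\mathfrak{Z}$ be its center.

In the first case, $\fM_0 \cong \mathfrak{Z} \vnt \fR \vnt \B(\ell^2)$ by Connes' theorem \cite{Connes76}. Since $\fR \cong M_2(\fR)$, the factor $\fR \vnt \B(\ell^2)$ has an automorphism $\beta$ that multiplies the trace by $1/2$. The nonzero powers of $\beta$ are outer, so $\beta$ is free, and the crossed product by $\beta$ is a factor of type III$_{1/2}$ \cite{Connes73}. Take $\Theta = \id \otimes \beta$.

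In the second case, $\fM_0 \cong \mathfrak{Z} \vnt \B(\ell^2)$, and $\mathfrak{Z} \cong L^\infty[0,1]$ because there are no minimal projections. Let $\beta \in \Aut(\mathfrak{Z})$ come from an aperiodic, ergodic, nonsingular transformation with no equivalent $\sigma$-finite invariant measure. Then $\beta$ is free and $\mathfrak{Z} \rtimes_\beta \bbZ$ is a factor of type III \cite[\S XIII.1]{Takesaki}. Take $\Theta = \beta \otimes \id$.
\end{proof}

A subset of $\omega_1$ is \textit{stationary} if it meets every closed unbounded subset. Jensen's principle $\diamondsuit$ is consistent with ZFC and implies the continuum hypothesis \cite{Jech}. We use it in the following equivalent form.

\begin{defn}\label{def:diamond}
The principle $\diamondsuit$ asserts that there are functions $g_\alpha:\alpha \rightarrow \bbC^\bbN$, for $\alpha < \omega_1$, such that for every $g:\omega_1 \rightarrow \bbC^\bbN$ the set $\{\alpha: g|_\alpha = g_\alpha\}$ is stationary.
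\end{defn}

\section{Excising a Family of Pure States}
\label{sec:excision}

In this section and the next we work in ZFC. We first define the sequences of projections along which we will iterate.

\begin{defn}\label{def:tower}
An \textit{excising tower} in a unital $C^*$-algebra $\fB$ is a sequence $(\fN_n)_{n \geq 0}$ of matrix subalgebras, with units $P_n$ and with $\fN_0 = \bbC\1$, such that:
\begin{enumerate}
\item\label{ite:nested} $P_{n+1} \leq P_n$, the projection $P_{n+1}$ commutes with $\fN_n$, and $P_{n+1}\fN_n \subset \fN_{n+1}$,
\item\label{ite:excise} $\lim_n \dist(P_nBP_n,\fN_n) = 0$ for all $B \in \fB$.
\end{enumerate}
Given an excising tower, we write $Q = \inf_n P_n \in \fB^{**}$ and let $\fC$ be the norm closure of $Q\fB Q$.
\end{defn}

If $\fN_n = \bbC P_n$ for all $n$, this is a decreasing sequence of projections excising a pure state.

\begin{lem}\label{lem:tower_basic}
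In an excising tower, every $P_m$ commutes with every $\fN_n$, and $P_m\fN_n \subset \fN_m$ for $m \geq n$. The maps $\fN_n \rightarrow \fC$, $X \mapsto XQ$ are isometric $*$-homomorphisms whose ranges increase and have dense union. In particular, $\fC$ is a UHF algebra with unit $Q$, and it is $\sigma$-weakly dense in $Q\fB^{**}Q$.
\end{lem}

\begin{proof}
The first assertion is clear for $m \leq n$. For $m > n$ and $X \in \fN_n$, write $X = XP_{n+1} + X(P_n - P_{n+1})$. The first term lies in $\fN_{n+1}$ and the second is annihilated on both sides by $P_m$, so the assertion follows by induction on $m - n$.

Thus $Q$ commutes with $\fN_n$. By weak* compactness some state evaluates to one on every $P_n$, so $Q \neq 0$. Since $\fN_n$ is simple, $X \mapsto XQ$ is isometric on it. We have $\fN_nQ = \fN_nP_{n+1}Q \subset \fN_{n+1}Q \subset Q\fB Q$, and the union of these algebras is dense in $Q\fB Q$ by Definition \ref{def:tower}\ref{ite:excise}.
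\end{proof}

The next lemma is the single step from which towers are built.

\begin{lem}\label{lem:one_step}
Let $\fB$ be a Kirchberg algebra, $\varphi$ a positive functional on $\fB$, $\cF \subset \fB$ a finite set, and $\varepsilon > 0$. There exist a matrix subalgebra $\fN \subset \fB$ with unit $P$ and a projection $F \in \fN$ such that
\[
\varphi(\1 - F) < \varepsilon, \qquad \tr(F) < \varepsilon, \qquad \dist(PBP,\fN) < \varepsilon \quad \text{for all } B \in \cF.
\]
\end{lem}

\begin{proof}
Suppose first that $\fB = \cO_2$, with generating isometries $S_1,S_2$. For a word $\mu$ in the letters $1,2$, let $S_\mu$ be the corresponding product. Choose $k \geq 1$ such that $2^{1-k} < \varepsilon$ and each $B \in \cF$ has distance less than $\varepsilon$ from the span of the $S_\mu S_\nu^*$ with $|\mu|,|\nu| \leq k$. Choose $l \geq 2$ with $\|\varphi\|/l < \varepsilon$ and set $m = 2kl$.

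Take nonzero projections $E_j$, $j \in \bbZ/m\bbZ$, with sum $\1$. By Theorem \ref{thm:kirchberg}\ref{ite:K0}, there are partial isometries $T_{1,j},T_{2,j}$ with initial projection $E_j$ whose range projections sum to $E_{j+1}$. The elements $T_i = \sum_j T_{i,j}$ satisfy the Cuntz relations, and
\begin{equation}\label{eq:shift}
T_iE_j = E_{j+1}T_i.
\end{equation}
By Theorem \ref{thm:kirchberg}\ref{ite:approx_inner}, we can conjugate all these elements by one unitary so as to make $T_i$ as close to $S_i$ as we like. We may therefore assume that each $B \in \cF$ has distance less than $\varepsilon$ from the span of the $T_\mu T_\nu^*$ with $|\mu|,|\nu| \leq k$.

Divide $\bbZ/m\bbZ$ into $l$ blocks of $2k$ consecutive indices. On one of the blocks, the sum of the $\varphi(E_j)$ is less than $\varepsilon$. After a cyclic relabeling, this block is $\{-k,\ldots,k-1\}$. Set
\[
P = E_k + \cdots + E_{m-1} \qquad \text{and} \qquad F = E_k + \cdots + E_{m-k-1},
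\]
so that $\varphi(\1 - F) < \varepsilon$. By \eqref{eq:shift}, the partial isometries $T_\gamma E_0$ with $|\gamma| \leq m-1$ have initial projection $E_0$ and mutually orthogonal ranges, and
\begin{equation}\label{eq:E_j}
E_j = \sum_{|\gamma| = j} T_\gamma E_0T_\gamma^* \qquad (0 \leq j \leq m-1).
\end{equation}
Hence the elements $T_\gamma E_0T_\delta^*$ with $k \leq |\gamma|,|\delta| \leq m-1$ are matrix units for a matrix subalgebra $\fN$ with unit $P$. For $k \leq j \leq m-1$, the projection $E_j$ has rank $2^j$ in $\fN$. Thus $\tr(F) < 2^{m-k}/2^{m-1} < \varepsilon$.

It remains to check that $PT_\mu T_\nu^*P \in \fN$ when $|\mu|,|\nu| \leq k$. Write $T_\mu T_\nu^* = \sum_{j=0}^{m-1}T_\mu E_jT_\nu^*$. The $j$th term has range projection under $E_{j+|\mu|}$ and initial projection under $E_{j+|\nu|}$. The integers $j + |\mu|$ and $j + |\nu|$ are at most $m + k - 1$, so compression by $P$ annihilates this term unless both lie in $[k,m-1]$. In that case the term belongs to $\fN$ by \eqref{eq:E_j}.

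Now let $\fB$ be arbitrary. By Theorem \ref{thm:kirchberg}\ref{ite:absorb}, after a small perturbation of $\cF$ we may assume that $\fB = \fB_1 \otimes \cO_\infty$ and $\cF \subset \fB_1 \otimes \1$, where $\fB_1$ is a Kirchberg algebra. The generators of $\cO_\infty$ have orthogonal ranges, so one of them, say $S$, satisfies $\varphi(\1 \otimes SS^*) < \varepsilon/2$. The projection $E = \1 - SS^*$ is nonzero and has class zero in $K_0$, so $E\cO_\infty E$ contains a unital copy $\fD$ of $\cO_2$. The algebra $\fB_1 \otimes \fD$ is isomorphic to $\cO_2$, has unit $\1 \otimes E$, and contains $(\1 \otimes E)\cF(\1 \otimes E)$. We apply the first case to it with $\varepsilon/2$ in place of $\varepsilon$.
\end{proof}

We now repeat this step inside the corner produced by the previous one.

\begin{thm}\label{thm:tower}
Let $\fB$ be a Kirchberg algebra, let $\varphi$ be a state on $\fB$, and let $\sigma$ be a nonzero representation of $\fB$ on a separable Hilbert space that is disjoint from $\pi_\varphi$. There exists an excising tower in $\fB$ such that $\sigma(Q) = 0$ and $\pi_\varphi(Q)$ is not a finite projection of $\pi_\varphi(\fB)''$.
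\end{thm}

\begin{proof}
Let $\psi$ be the composition of $\sigma$ with a faithful normal state of $\sigma(\fB)''$. By disjointness there is a central projection $Z \in \fB^{**}$ with $\varphi(Z) = 1$ and $\psi(Z) = 0$. Let $(B_k)_{k \geq 1}$ be dense in $\fB$ and let $\varepsilon_n = 2^{-n-2}$. For $n \geq 1$ we construct $\fN_n$ as in Definition \ref{def:tower}\ref{ite:nested}, together with a projection $F_n \in \fN_n$, such that
\begin{equation}\label{eq:tower_estimates}
\begin{gathered}
\varphi(P_{n-1} - F_n) < 2\varepsilon_n, \qquad \psi(P_n) < \varepsilon_n, \qquad \tr(F_n) < \varepsilon_n,\\
\dist(P_nB_kP_n,\fN_n) < \varepsilon_n \quad \text{for } k \leq n.
\end{gathered}
\end{equation}
Since $F_n \leq P_n$, the first inequality guarantees that $\varphi(P_n) > 1/2$ at every stage.

Suppose $\fN_{n-1}$ has been constructed and let $(E_{ij})_{i,j \leq d}$ be matrix units for it. The formula $\gamma(X) = \sum_i E_{i1}XE_{1i}$ defines a $*$-homomorphism from $E_{11}\fB E_{11}$ into the commutant of $\fN_{n-1}$, with $\gamma(E_{11}) = P_{n-1}$. The functional $\varphi \circ \gamma$ is supported under $ZE_{11}$, while $\psi \circ \gamma$ vanishes on $ZE_{11}$. By the Kaplansky density theorem, there is a positive contraction $H \in E_{11}\fB E_{11}$ such that $\varphi(\gamma(E_{11} - H))$ and $\psi(\gamma(H))$ are less than $\varepsilon_n/2$. By real rank zero we may take $H$ to have finite spectrum. Its spectral projection $E$ for the interval $(1/2,1]$ then satisfies
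\[
\varphi(\gamma(E_{11} - E)) < \varepsilon_n \qquad \text{and} \qquad \psi(\gamma(E)) < \varepsilon_n.
\]
In particular $E \neq 0$.

Apply Lemma \ref{lem:one_step} to the algebra $E\fB E$, the functional $\varphi \circ \gamma$, the elements $EE_{1i}B_kE_{j1}E$ with $i,j \leq d$ and $k \leq n$, and the number $\varepsilon_n/d^2$. With the resulting $\fN$, $P$, and $F$, define
\[
\fN_n = \sum_{i,j}E_{i1}\fN E_{1j}, \qquad P_n = \gamma(P), \qquad F_n = \gamma(F).
\]
Then $\fN_n \cong M_d(\bbC) \otimes \fN$ has unit $P_n$, and $P_nE_{ij} = E_{i1}PE_{1j} \in \fN_n$. The first three estimates in \eqref{eq:tower_estimates} are immediate. The last follows from
\[
P_nB_kP_n = \sum_{i,j}E_{i1}(PE_{1i}B_kE_{j1}P)E_{1j}.
\]

By recursion we obtain an excising tower. We have $\psi(Q) = 0$, hence $\sigma(Q) = 0$. Moreover $\varphi(Q) \geq 1/2$ and $\varphi(Q - F_nQ) \leq \varphi(P_n - F_n) \rightarrow 0$. If $\pi_\varphi(Q)$ were finite, then the corner of $\pi_\varphi(\fB)''$ that it determines would have a faithful normal tracial state. Its value on $\pi_\varphi(F_nQ)$ would be $\tr(F_n)$, so $\pi_\varphi(F_nQ)$ would tend to zero strongly. This contradicts $\varphi(F_nQ) \rightarrow \varphi(Q)$.
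\end{proof}

\section{Adjoining the Endpoint of a Deformation}
\label{sec:deformation}

Throughout this section, $\fB$ is a Kirchberg algebra. We begin with the iteration in nested corners, in the form used in the proof of \cite[Thm.~5.5]{SpiegelPflaum}.

\begin{lem}\label{lem:iteration}
Let $(\fN_n)$ be an excising tower in $\fB$ and let $\theta \in \Aut(\fC)$. There exist unitaries $U_n \in \fB$, $n \geq 1$, that commute with every $P_m$ and satisfy
\begin{equation}\label{eq:corner}
U_n = P_nU_nP_n + \1 - P_n,
\end{equation}
such that the products $V_n = U_n\cdots U_1$ have the following properties.
\begin{enumerate}
\item\label{ite:converge} If $\sigma$ is a representation of $\fB$ with $\sigma(Q) = 0$, then $\sigma(V_n)$ converges strongly to a unitary $V_\sigma$. It commutes with each $\sigma(P_n)$, and $V_\sigma\sigma(\1 - P_n) = \sigma(V_n(\1 - P_n))$.
\item\label{ite:implement} For all $k$ and all $X,Y \in \fN_k$,
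\[
\limsup_{n \rightarrow \infty}\,\sup_{m \geq n}\|(V_mX - YV_m)P_n\| \leq \|\theta(XQ) - YQ\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Automorphisms of UHF algebras are approximately inner, and unitaries of $\fC$ can be approximated by unitaries of $\bigcup_n\fN_nQ$. Repeating terms if necessary, we find unitaries $W_n$ of the algebras $\fN_n$, with $W_0 = \1$, such that $\Ad(W_nQ) \rightarrow \theta$ pointwise in norm. Set $U_n = W_nW_{n-1}^* + \1 - P_n$. Since $W_nW_{n-1}^*$ is a unitary of $\fN_n$, this is a unitary that satisfies \eqref{eq:corner} and commutes with every $P_m$. By induction,
\begin{equation}\label{eq:shells}
V_m = \sum_{j=0}^{m-1}W_j(P_j - P_{j+1}) + W_m.
\end{equation}

(a) For $m \geq n$ we have $V_m(\1 - P_n) = V_n(\1 - P_n)$, and likewise for the adjoints. Since $\sigma(\1 - P_n)$ increases to $\1$, both $\sigma(V_m)$ and $\sigma(V_m^*)$ converge strongly. The limit has the stated properties.

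(b) Let $m \geq n \geq k$. By \eqref{eq:shells}, the element $(V_mX - YV_m)P_n$ is the orthogonal sum of $W_mX - YW_m$ and the elements $(W_jX - YW_j)(P_j - P_{j+1})$ with $n \leq j < m$. For $j \geq k$, Lemma \ref{lem:tower_basic} gives $W_jX - YW_j \in \fN_j$, so
\[
\|W_jX - YW_j\| = \|(W_jX - YW_j)Q\| = \|\Ad(W_jQ)(XQ) - YQ\|.
\]
The right side tends to $\|\theta(XQ) - YQ\|$.
\end{proof}

To see this as a deformation, associate to each pure state $\omega$ of $\fC$ the pure state $\psi_\omega(B) = \omega(QBQ)$ of $\fB$. Since $V_nQ = W_nQ$, we have $\psi_\omega(V_n^*BV_n) \rightarrow \psi_{\omega \circ \theta^{-1}}(B)$ uniformly in $\omega$. We will enlarge $\fB$ so that a single unitary achieves this limit. The following notion describes the representations that are unaffected by the enlargement.

\begin{defn}
Let $\fA_0 \subset \fA$ be a unital inclusion of $C^*$-algebras. A representation $\sigma:\fA_0 \rightarrow \B(\cK)$ is \textit{rigid in $\fA$} if it has exactly one u.c.p.\ extension $\fA \rightarrow \B(\cK)$ and this extension is a representation.
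\end{defn}

By Arveson's extension theorem, at least one u.c.p.\ extension always exists.

\begin{lem}\label{lem:rigid}
Let $\sigma$ be a representation of $\fA_0$ that is rigid in $\fA$, with extension $\bar\sigma$. Then $\bar\sigma(\fA)'' = \sigma(\fA_0)''$. If $\pi$ is a representation of $\fA$ and $\pi|_{\fA_0}$ contains a copy of $\sigma$ on a subspace $\cK$, then $\cK$ is invariant under $\pi(\fA)$ and carries a copy of $\bar\sigma$.
\end{lem}

\begin{proof}
For a unitary $U \in \sigma(\fA_0)'$, the map $\Ad U \circ \bar\sigma$ also extends $\sigma$, so it equals $\bar\sigma$. This proves the first assertion. For the second, the compression of $\pi$ to $\cK$ is a u.c.p.\ extension of $\sigma$, so it is $\bar\sigma$. Since this compression is multiplicative, $\cK$ is invariant.
\end{proof}

\begin{thm}\label{thm:extension}
Let $(\fN_n)$ be an excising tower in $\fB$ such that $\sigma_0(Q) = 0$ for some irreducible representation $\sigma_0$, and let $\theta \in \Aut(\fC)$. There exists a Kirchberg algebra $\tB$, containing $\fB$ unitally and generated by $\fB$ and a unitary $V$, such that:
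\begin{enumerate}
\item\label{ite:covariant} in $\tB^{**}$, the unitary $V$ commutes with $Q$ and $VCV^* = \theta(C)$ for all $C \in \fC$,
\item\label{ite:off} every representation $\sigma$ of $\fB$ with $\sigma(Q) = 0$ is rigid in $\tB$,
\item\label{ite:on} the elements $CV^n$ with $C \in \fC$ and $n \in \bbZ$ span a $\sigma$-weakly dense $*$-subalgebra of $Q\tB^{**}Q$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\fB$ is simple, we may identify it with $\sigma_0(\fB)$. Let $V = V_{\sigma_0}$ be the unitary from Lemma \ref{lem:iteration} and let $\tB = C^*(\fB,V)$. Then $V$ commutes with each $P_n$, and
\begin{equation}\label{eq:relation}
V(\1 - P_n) = V_n(\1 - P_n) \in \fB.
\end{equation}

(a) It follows that $V$ commutes with $Q$ in $\tB^{**}$. Let $X,Y \in \fN_k$. Strong limits do not increase norms, so Lemma \ref{lem:iteration}\ref{ite:implement} bounds $\limsup_n\|(VX - YV)P_n\|$ by $\|\theta(XQ) - YQ\|$. Since $Q \leq P_n$, we obtain
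\[
\|V(XQ) - (YQ)V\| \leq \|\theta(XQ) - YQ\|
\]
in $\tB^{**}$. Given $C \in \fC$, we let $k$ grow and choose $X,Y \in \fN_k$ with $XQ \rightarrow C$ and $YQ \rightarrow \theta(C)$. This gives $VC = \theta(C)V$.

(b) Let $\Phi$ be a u.c.p.\ extension of $\sigma$. The algebra $\fB$ lies in the multiplicative domain of $\Phi$, so \eqref{eq:relation} gives $\Phi(V)\sigma(\1 - P_n) = V_\sigma\sigma(\1 - P_n)$ for all $n$. Hence $\Phi(V) = V_\sigma$. As this is unitary, $V$ also lies in the multiplicative domain. Therefore $\Phi$ is a representation, and it is determined by $\sigma$.

(c) By \eqref{eq:relation} we have $V(\1 - Q) \in \fB^{**}$. Thus $\tB^{**}$ is generated by $\fB^{**}$ and $VQ = QVQ$. The compression by $Q$ of a word in $VQ$, $V^*Q$, and elements of $\fB^{**}$ is a word in $VQ$, $V^*Q$, and elements of $Q\fB^{**}Q$. By Lemma \ref{lem:tower_basic}, the von Neumann algebra $Q\tB^{**}Q$ is therefore generated by $\fC$ and $VQ$. Together with \ref{ite:covariant}, this proves \ref{ite:on}.

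We must still show that the separable algebra $\tB$ is a Kirchberg algebra. Let $Z$ be the central support of $Q$ in $\tB^{**}$. By \ref{ite:off} and Lemma \ref{lem:rigid}, the summand $(\1 - Z)\tB^{**}$ is generated by an image of $\fB$, so it is injective. By \ref{ite:on}, the corner $Q\tB^{**}Q$ is generated by an image of the nuclear algebra $\fC \rtimes_\theta \bbZ$. Hence this corner is injective, and so is $Z\tB^{**}$. Thus $\tB$ is nuclear.

Finally, let $B \in \tB$ be positive with norm one. Choose a vector state $\omega$ of the defining representation of $\tB$ with $\omega(B) > 1/2$. The restriction $\omega|_\fB$ is pure with GNS representation $\sigma_0$. By \ref{ite:off} and Lemma \ref{lem:rigid}, its only state extension to $\tB$ is $\omega$. Since $\fB$ is separable and has real rank zero, there are projections $E_1 \geq E_2 \geq \cdots$ in $\fB$ with $\omega(E_n) = 1$ and $\|E_nXE_n - \omega(X)E_n\| \rightarrow 0$ for all $X \in \fB$ \cite[Prop.~5.4]{SpiegelPflaum}.

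We claim that $E_nBE_n \geq \frac{1}{2}E_n$ for some $n$. Otherwise there are states $\omega_n$ of $\tB$ with $\omega_n(E_n) = 1$ and $\omega_n(B) < 1/2$. A weak* cluster point of these evaluates to one on every $E_n$, so it extends $\omega|_\fB$ and equals $\omega$. This contradicts $\omega(B) > 1/2$ and proves the claim. Taking an isometry $S \in \fB$ with $E_nS = S$, we get $S^*BS \geq \frac{1}{2}\1$. Hence $X^*BX = \1$ for some $X \in \tB$, and $\tB$ is simple and purely infinite.
\end{proof}

We turn to the representations in which $Q$ does not vanish.

\begin{defn}
Let $\fA_0 \subset \fA$ be a unital inclusion and let $(\cH,\pi)$ be a representation of $\fA$. A closed $\pi(\fA_0)$-invariant subspace $\cK \subset \cH$ is \textit{liftable over $\fA_0$} if some unital $*$-subalgebra $\fD \subset \pi(\fA)'$ leaves $\cK$ invariant and restricts to a weakly dense subalgebra of $(\pi(\fA_0)|_\cK)'$.
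\end{defn}

Such a subspace remains liftable if $\fA$ is replaced by an intermediate subalgebra, or if $\cK$ is cut down by a central projection of $(\pi(\fA_0)|_\cK)''$. In both cases the same $\fD$ works.

\begin{lem}\label{lem:twist}
Assume the hypotheses of Theorem \ref{thm:extension}. Let $(\cK,\rho)$ be a representation of $\fB$ in which $\rho(Q)$ has central support $\1$. Set $\cK_0 = \rho(Q)\cK$ and $\fM_0 = (\rho(\fC)|_{\cK_0})''$, and suppose that $\Theta \circ \rho = \rho \circ \theta$ on $\fC$ for a free automorphism $\Theta$ of $\fM_0$ such that $\fM_0 \rtimes_\Theta \bbZ$ is of type III.

Let $(\cH,\pi)$ be a representation of $\tB$ such that $\pi|_\fB$ contains $(\cK,\rho)$, with $\cK$ liftable over $\fB$. Then the subrepresentation of $\pi$ generated by $\cK$ is of type III, and its unitary equivalence class does not depend on $\pi$.
\end{lem}

\begin{proof}
Let $\fD$ witness that $\cK$ is liftable. The subspace $\cK_0$ reduces both $\pi(\fC)$ and $\fD$. By Lemma \ref{lem:tower_basic}, $\fM_0$ is the corner of $\rho(\fB)''$ determined by $\rho(Q)$. Hence $\fM_0' = \rho(\fB)'|_{\cK_0}$, and $\fD|_{\cK_0}$ is weakly dense in $\fM_0'$.

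For $n \neq 0$, let $T_n$ be the compression of $\pi(V)^n$ to $\cK_0$. It commutes with $\fD|_{\cK_0}$, so $T_n \in \fM_0$. By Theorem \ref{thm:extension}\ref{ite:covariant}, we have $T_nX = \Theta^n(X)T_n$ for $X \in \rho(\fC)$, hence for all $X \in \fM_0$. Freeness gives $T_n = 0$. Thus the subspaces $\pi(V)^n\cK_0$, $n \in \bbZ$, are mutually orthogonal. Let $\cL$ be their closed span. For $C \in \fC$ and $\Psi \in \cK_0$,
\[
\pi(C)\pi(V)^n\Psi = \pi(V)^n\Theta^{-n}(\rho(C))\Psi.
\]
Identifying $\cL$ with $\ell^2(\bbZ,\cK_0)$, we see that $\pi(\fC)$ and $\pi(V)$ generate $\fM_0 \rtimes_\Theta \bbZ$ on $\cL$.

Let $\widetilde\cK$ be the closed span of $\pi(\tB)\cK$. Since $\rho(Q)$ has central support $\1$, the subspace $\cK_0$ is cyclic for $\rho$. It is therefore cyclic for $\pi|_{\widetilde\cK}$, and $\pi(Q)$ has central support $\1$ in this subrepresentation. By Theorem \ref{thm:extension}\ref{ite:on}, we have $\pi(Q)\widetilde\cK = \cL$, and the corresponding corner of $(\pi(\tB)|_{\widetilde\cK})''$ is $\fM_0 \rtimes_\Theta \bbZ$. Hence $\pi|_{\widetilde\cK}$ is of type III.

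For $\Psi,\Omega \in \cK_0$, the normal functional $f(X) = \langle\Psi,\pi(X)\Omega\rangle$ on $\tB^{**}$ satisfies
\[
f(X) = f(QXQ) \qquad \text{and} \qquad f(CV^n) = \delta_{n,0}\langle\Psi,\rho(C)\Omega\rangle.
\]
By Theorem \ref{thm:extension}\ref{ite:on}, these conditions determine $f$ in terms of $\rho$ alone. Since $\cK_0$ is cyclic, such functionals determine $\pi|_{\widetilde\cK}$ up to unitary equivalence.
\end{proof}

Combining these results gives the successor step of the construction.

\begin{cor}\label{cor:step}
Let $\varphi$ be a state on a Kirchberg algebra $\fB$ such that $\pi_\varphi(\fB)''$ is semifinite and has no minimal projections. Let $\sigma$ be a representation of $\fB$ on a separable Hilbert space that is disjoint from $\pi_\varphi$ and has an irreducible subrepresentation. There exist a Kirchberg algebra $\tB$ containing $\fB$ unitally and a nonzero type III representation $\widetilde\sigma$ of $\tB$ on a separable Hilbert space such that:
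\begin{enumerate}
\item\label{ite:protect} every subrepresentation of $\sigma$ is rigid in $\tB$,
\item\label{ite:kill} if $\pi$ is a representation of $\tB$ and $\pi|_\fB$ contains a copy of $\pi_\varphi$ on a subspace that is liftable over $\fB$, then $\pi$ contains a copy of $\widetilde\sigma$.
\end{enumerate}
\end{cor}

\begin{proof}
Take the excising tower from Theorem \ref{thm:tower}. The corner $\fM$ of $\pi_\varphi(\fB)''$ determined by $\pi_\varphi(Q)$ satisfies the hypotheses of Lemma \ref{lem:scaling}. Let $\fM_0$ and $\Theta$ be as in that lemma. Let $Z$ be the central support in $\pi_\varphi(\fB)''$ of the unit of $\fM_0$, and let $\rho$ be the restriction of $\pi_\varphi$ to $Z\cH_\varphi$. Then $\rho(Q)$ is the unit of $\fM_0$, and it has central support $\1$ in $\rho(\fB)''$.

The algebras $\rho(\fC)$ and $\Theta(\rho(\fC))$ are weakly dense in $\fM_0$ and isomorphic to the simple algebra $\fC$. By Theorem \ref{thm:powers}, after composing $\Theta$ with an inner automorphism we have $\Theta(\rho(\fC)) = \rho(\fC)$. Define $\theta \in \Aut(\fC)$ by $\rho \circ \theta = \Theta \circ \rho$ and let $\tB$ be given by Theorem \ref{thm:extension}. Since $\sigma(Q) = 0$, part \ref{ite:protect} holds.

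If $\pi$ is as in \ref{ite:kill}, then $\pi|_\fB$ contains a copy of $\rho$ on a nonzero separable liftable subspace. By Lemma \ref{lem:twist}, this subspace generates a type III subrepresentation that is the same, up to equivalence, for all such $\pi$. Call it $\widetilde\sigma$. If there is no such $\pi$, then \ref{ite:kill} is vacuous, and we take for $\widetilde\sigma$ any cyclic type III representation, which exists by Glimm's theorem.
\end{proof}

\section{Applying the Diamond Principle}
\label{sec:diamond}

We will now iterate Corollary \ref{cor:step} $\omega_1$ times. An increasing family $(\fA_\alpha)_{\alpha < \omega_1}$ of separable $C^*$-algebras with a common unit is a \textit{continuous chain} if $\fA_\alpha$ is the closure of $\bigcup_{\beta < \alpha}\fA_\beta$ for each limit ordinal $\alpha$. Its union is complete, since every sequence in the union lies in a single $\fA_\alpha$.

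\begin{lem}\label{lem:reflection}
Let $\fA$ be the union of a continuous chain $(\fA_\alpha)$ and let $(\cH,\pi)$ be a representation of $\fA$ with cyclic vector $\Omega$. There is a closed unbounded set of limit ordinals $\alpha$ for which $\cH_\alpha = \overline{\pi(\fA_\alpha)\Omega}$ is liftable over $\fA_\alpha$.
\end{lem}

\begin{proof}
Each separable subset of $\cH$ lies in some $\cH_\alpha$, and by Theorem \ref{thm:RvD} the set $\pi(\fA)_\sa\Omega + i(\pi(\fA)')_\sa\Omega$ is dense in $\cH$. We can therefore choose recursively a continuous chain $(\fD_\alpha)$ of unital subalgebras of $\pi(\fA)'$ and a function $h:\omega_1 \rightarrow \omega_1$ such that
\[
\fD_\alpha\Omega \subset \cH_{h(\alpha)} \qquad \text{and} \qquad \cH_\alpha \subset \overline{\pi(\fA_{h(\alpha)})_\sa\Omega + i(\fD_{\alpha+1})_\sa\Omega}.
\]
The limit ordinals $\alpha$ with $h(\beta) < \alpha$ for all $\beta < \alpha$ form a closed unbounded set. For such $\alpha$, continuity of the chains gives $\fD_\alpha\Omega \subset \cH_\alpha$, so $\fD_\alpha$ leaves $\cH_\alpha$ invariant. It also shows that $\pi(\fA_\alpha)_\sa\Omega + i(\fD_\alpha)_\sa\Omega$ is dense in $\cH_\alpha$. By Theorem \ref{thm:RvD}, the algebra $\fD_\alpha|_{\cH_\alpha}$ is weakly dense in $(\pi(\fA_\alpha)|_{\cH_\alpha})'$.
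\end{proof}

\begin{thm}\label{thm:main}
Assume $\diamondsuit$. There exists a unital, simple, nuclear, purely infinite $C^*$-algebra $\fA$ of density character $\aleph_1$ such that every representation of $\fA$ is a direct sum of representations on separable Hilbert spaces, each of which is irreducible or of type III.
\end{thm}

\begin{proof}
Let $(g_\alpha)$ be as in Definition \ref{def:diamond}. We construct a continuous chain $(\fA_\alpha)$ of Kirchberg algebras and, for each $\beta < \omega_1$, a nonzero representation $\sigma_\beta$ of $\fA_{\beta+1}$ on a separable Hilbert space that is irreducible or of type III. We maintain the condition
\begin{equation}\label{eq:invariant}
\sigma_\beta \text{ is rigid in } \fA_\alpha \text{ whenever } \beta < \alpha.
\end{equation}
As soon as $\fA_\beta$ is defined, we fix a dense sequence $(A_{\beta,n})_{n \in \bbN}$ in it.

Set $\fA_0 = \cO_2$. At a limit ordinal $\alpha$, let $\fA_\alpha$ be the inductive limit of the earlier algebras, which is a Kirchberg algebra. Condition \eqref{eq:invariant} persists, because a u.c.p.\ extension of $\sigma_\beta$ to $\fA_\alpha$ is determined and multiplicative on a dense subalgebra.

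Suppose $\fA_\alpha$ is defined. We call $\alpha$ \textit{active} if it is a limit ordinal and there is a state $\varphi_\alpha$ on $\fA_\alpha$ with
\[
(\varphi_\alpha(A_{\beta,n}))_{n \in \bbN} = g_\alpha(\beta) \quad \text{for all } \beta < \alpha.
\]
There is at most one such state. For active $\alpha$, put $\fM_\alpha = \pi_{\varphi_\alpha}(\fA_\alpha)''$. We distinguish three cases.
\begin{enumerate}
\item If $\alpha$ is not active, set $\fA_{\alpha+1} = \fA_\alpha$ and let $\sigma_\alpha$ be any irreducible representation. In particular, $\sigma_0$ is irreducible.
\item\label{ite:case_keep} If $\alpha$ is active and $\fM_\alpha$ has a minimal projection or a nonzero type III summand, set $\fA_{\alpha+1} = \fA_\alpha$. Let $\sigma_\alpha$ be a nonzero subrepresentation of $\pi_{\varphi_\alpha}$ that is irreducible or of type III.
\item\label{ite:case_twist} Otherwise $\alpha$ is active and $\fM_\alpha$ is semifinite without minimal projections. Let $\sigma$ be the direct sum of the extensions to $\fA_\alpha$ of the countably many $\sigma_\beta$ with $\beta < \alpha$. By Lemma \ref{lem:rigid} each summand is irreducible or of type III, so $\sigma$ is disjoint from $\pi_{\varphi_\alpha}$. Apply Corollary \ref{cor:step} to $\fA_\alpha$, $\varphi_\alpha$, and $\sigma$, and set $\fA_{\alpha+1} = \tB$ and $\sigma_\alpha = \widetilde\sigma$.
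\end{enumerate}
In the first two cases \eqref{eq:invariant} is trivially preserved. In the third, each $\sigma_\beta$ with $\beta < \alpha$ has a unique u.c.p.\ extension to $\fA_\alpha$, and this extension is rigid in $\fA_{\alpha+1}$ by Corollary \ref{cor:step}\ref{ite:protect}. So \eqref{eq:invariant} is preserved again.

Let $\fA = \bigcup_\alpha\fA_\alpha$. As a directed union of Kirchberg algebras with a common unit, $\fA$ is simple, nuclear, and purely infinite. Its density character is at most $\aleph_1$, and every $\sigma_\beta$ is rigid in $\fA$.

Let $(\cH,\pi)$ be a representation of $\fA$ with a cyclic unit vector $\Omega$, and let $\varphi$ be the associated state. Define $g(\beta) = (\varphi(A_{\beta,n}))_{n \in \bbN}$. By $\diamondsuit$ and Lemma \ref{lem:reflection}, there is a limit ordinal $\alpha$ such that $g|_\alpha = g_\alpha$ and $\cH_\alpha$ is liftable over $\fA_\alpha$. Then $\alpha$ is active, $\varphi_\alpha = \varphi|_{\fA_\alpha}$, and $\fA_\alpha$ acts on $\cH_\alpha$ by a copy of $\pi_{\varphi_\alpha}$.

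It follows that $\pi|_{\fA_{\alpha+1}}$ contains a copy of $\sigma_\alpha$. In case \ref{ite:case_keep} this holds by the choice of $\sigma_\alpha$, and in case \ref{ite:case_twist} it holds by Corollary \ref{cor:step}\ref{ite:kill}. By Lemma \ref{lem:rigid}, the subspace carrying this copy is invariant under $\pi(\fA)$, and $\fA$ generates the same von Neumann algebra on it as $\fA_{\alpha+1}$ does.

Thus every nonzero representation of $\fA$ has a nonzero subrepresentation on a separable Hilbert space that is irreducible or of type III. A maximal orthogonal family of such subrepresentations gives the desired decomposition. In particular, $\fA$ has no factor representation of type II. Since $\fA$ is unital, simple, and infinite-dimensional, it is not of type I, so by Glimm's theorem it is not separable.
\end{proof}

Applying the theorem to the universal representation gives the answer to the question from the introduction.

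\begin{cor}\label{cor:final}
Assume $\diamondsuit$. There exists a simple nuclear $C^*$-algebra that is not of type I and whose bidual is the direct sum of a product of type I factors and an algebra of type III. It has no nonzero representation of type II. Consequently, if ZFC is consistent, it does not prove that every $C^*$-algebra without type II representations is of type I.
\end{cor}

\section{Comparison with the Case of Martin's Axiom}
\label{sec:MA}

The algebra of Theorem \ref{thm:main} is small: it has density character $\aleph_1$ and acts irreducibly on a separable Hilbert space. We now show that under Martin's axiom, algebras this small behave like separable ones. Recall that Martin's axiom asserts that in a partially ordered set with the countable chain condition, any family of fewer than $2^{\aleph_0}$ dense sets is met by a filter. It is consistent with $2^{\aleph_0} > \aleph_1$ \cite{Jech}.

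We will use Glimm's lemma in the following form \cite[Lem.~1.4.11]{BrownOzawa}. If a separable unital $C^*$-subalgebra of $\B(\cH)$ contains no nonzero compact operator, then each of its states is the weak* limit of the vector states of an orthonormal sequence.

\begin{thm}\label{thm:MA}
Assume Martin's axiom. Let $\cH$ be a separable Hilbert space and let $\fA \subset \B(\cH)$ be an irreducible unital $C^*$-algebra that contains no nonzero compact operator and has density character less than $2^{\aleph_0}$. Then $\fA$ has a factor representation of type II.
\end{thm}

\begin{proof}
Regard the CAR algebra $\fC$ as the closure of $\bigcup_nM_{2^n}(\bbC)$, with embeddings $X \mapsto X \oplus X$. For each $n$, fix a countable dense set $\cW_n$ of isometries $\bbC^{2^n} \rightarrow \cH$. Each $W \in \cW_n$ defines a u.c.p.\ map $\Phi_W:\fA \rightarrow \fC$ by $\Phi_W(A) = W^*AW$. Let $\cY$ be the countable set of all these maps, with the topology of pointwise norm convergence.

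We claim that for $W \in \cW_n$, every neighborhood of $\Phi_W$ contains some $\Phi_{W'}$ with $W' \in \cW_{n+1}$. Let $\cF \subset \fA$ be a finite set containing $\1$, and fix a unit vector $\Omega \in \cH$. By the Kadison transitivity theorem, $W$ sends the standard basis vectors $e_j$ to $A_j\Omega$ for some $A_j \in \fA$. Glimm's lemma provides an orthonormal sequence $(\Omega_k)$ whose vector states converge to that of $\Omega$ on the $C^*$-algebra generated by $\cF$ and the $A_j$. Define $X_ke_j = A_j\Omega_k$. For $A \in \cF$ we have
\[
X_k^*AX_k \rightarrow W^*AW, \qquad W^*AX_k \rightarrow 0, \qquad X_k^*AW \rightarrow 0.
\]
Thus for large $k$ the row operator $(W\ X_k)$ is close to an isometry, and it compresses each $A \in \cF$ approximately to $\Phi_W(A) \oplus \Phi_W(A)$. A nearby $W' \in \cW_{n+1}$ proves the claim.

Order the nonempty open subsets of $\cY$ by inclusion. Since $\cY$ is countable, the countable chain condition holds. Fix a dense set $\cF_0 \subset \fA$ of size less than $2^{\aleph_0}$ and a countable dense subset $\mathcal{X}$ of the unit ball of $\bigcup_nM_{2^n}(\bbC)$. For $A \in \cF_0$ and $k \in \bbN$, the open sets $O$ for which $\{\Phi(A): \Phi \in O\}$ has diameter less than $1/k$ clearly form a dense set. For finite $\cF \subset \cF_0$, $X \in \mathcal{X}$, and $k \in \bbN$, consider also the open sets $O$ for which there is a contraction $A \in \fA$ with
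\begin{equation}\label{eq:generic}
\|\Phi(B^*AC) - \Phi(B)^*X\Phi(C)\| < 1/k \quad \text{for all } B,C \in \cF \text{ and } \Phi \in O.
\end{equation}
These form a dense set as well. Indeed, by the claim, any nonempty open set contains some $\Phi_W$ with $W \in \cW_n$ and $n$ so large that $X \in M_{2^n}(\bbC)$. By the Kaplansky density theorem, $WXW^*$ is a strong limit of contractions in $\fA$. One of them satisfies the inequalities in \eqref{eq:generic} for $\Phi = \Phi_W$, and hence on a neighborhood of $\Phi_W$.

By Martin's axiom, some filter meets all these dense sets. Along it, the maps in $\cY$ converge pointwise in norm to a u.c.p.\ map $\Phi:\fA \rightarrow \fC$. For all $\cF$, $X$, and $k$ as above, there is a contraction $A$ for which this limit satisfies the inequalities in \eqref{eq:generic}, with $\leq$ in place of $<$.

Represent $\fC$ by the GNS construction of its trace, so that $\fC'' = \fR$, and let $\Phi = S^*\pi(\,\cdot\,)S$ be the minimal Stinespring dilation. The inequalities say that
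\[
\|S^*\pi(B)^*(\pi(A) - SXS^*)\pi(C)S\| \leq 1/k \quad \text{for all } B,C \in \cF.
\]
By minimality, $SXS^*$ is a weak limit of contractions in $\pi(\fA)$. Hence $S\fR S^* \subset \pi(\fA)''$, and in particular $E = SS^* \in \pi(\fA)''$. Since $S^*\pi(\fA)S \subset \fR$, we conclude that $E\pi(\fA)''E = S\fR S^*$. The projection $E$ has central support $\1$ by minimality, so $\pi(\fA)''$ is a factor of type II.
\end{proof}

An irreducible representation of an infinite-dimensional, unital, simple $C^*$-algebra contains no nonzero compact operator. Theorems \ref{thm:main} and \ref{thm:MA} therefore combine as follows.

\begin{cor}
If ZFC is consistent, then the following statement is independent of it: every infinite-dimensional, unital, simple $C^*$-algebra of density character $\aleph_1$ that acts irreducibly on a separable Hilbert space has a nonzero representation of type II.
\end{cor}

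\appendix
\section{Conjugacy of Weakly Dense UHF Subalgebras}

Powers proved that isomorphic weakly dense UHF subalgebras of a factor with separable predual are unitarily conjugate \cite{Powers}. We need the statement for properly infinite von Neumann algebras that may have a center, and we include the short back-and-forth argument. It uses standard facts from \cite{Glimm60}. In a UHF algebra, the relative commutant of a unital matrix subalgebra is UHF, and its isomorphism class depends only on the ambient algebra and the size of the matrices. Moreover, such a subalgebra can be enlarged to one that approximately contains any given finite set.

\begin{thm}\label{thm:powers}
Let $\fM$ be a properly infinite von Neumann algebra with separable predual, and let $\fC_1,\fC_2 \subset \fM$ be isomorphic, weakly dense, unital UHF subalgebras. Then $W\fC_1W^* = \fC_2$ for some unitary $W \in \fM$.
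\end{thm}

\begin{proof}
All matrix subalgebras in this proof contain $\1$. Suppose that $\fD_1$ and $\fD_2$ are weakly dense copies of $\fC_1$ in $\fM$, and that $\fL \subset \fN \subset \fD_1$ are matrix subalgebras with $\fL \subset \fD_2$. We claim that there are unitaries $U \in \fL' \cap \fM$, arbitrarily close to $\1$ in the strong topology, such that $U\fN U^* \subset \fD_2$.

The algebras $\fL' \cap \fD_1$ and $\fL' \cap \fD_2$ are isomorphic and weakly dense in the properly infinite algebra $\fL' \cap \fM$. In particular, $\fL' \cap \fD_2$ contains a unital copy of $\fL' \cap \fN$. Any two unital copies of a matrix algebra in $\fL' \cap \fM$ are unitarily conjugate, since their diagonal matrix units are properly infinite with central support $\1$ and hence equivalent to $\1$. So there is a unitary $U_0 \in \fL' \cap \fM$ with $U_0\fN U_0^* \subset \fD_2$. By the Kaplansky density theorem, $U_0$ is a strong limit of unitaries $U_1 \in \fL' \cap \fD_2$. The unitaries $U = U_1^*U_0$ prove the claim.

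Fix a complete metric $d$ for the strong topology on the unitary group of $\fM$, and dense sequences $(X_j)$ in $\fC_1$ and $(Y_j)$ in $\fC_2$. Starting from $W_0 = \1$ and $\fL_0 = \bbC\1$, we construct unitaries $W_n$ and increasing matrix subalgebras $\fL_n \subset W_n\fC_1W_n^* \cap \fC_2$ such that $W_{n+1}W_n^*$ commutes with $\fL_n$ and $d(W_{n+1},W_n) < 2^{-n}$.

For even $n$, choose a matrix subalgebra $\fN$ with $\fL_n \subset \fN \subset W_n\fC_1W_n^*$ that contains $W_nX_jW_n^*$ up to $2^{-n}$ for all $j \leq n$. The claim gives $U$ near $\1$ with $U\fN U^* \subset \fC_2$. Set $W_{n+1} = UW_n$ and $\fL_{n+1} = U\fN U^*$. For odd $n$, choose $\fL_{n+1}$ with $\fL_n \subset \fL_{n+1} \subset \fC_2$ that contains $Y_j$ up to $2^{-n}$ for all $j \leq n$. The claim gives $U$ near $\1$ with $U\fL_{n+1}U^* \subset W_n\fC_1W_n^*$. Set $W_{n+1} = U^*W_n$.

The $W_n$ converge to a unitary $W$, and $WW_n^*$ commutes with $\fL_n$. Hence $W^*\fL_nW = W_n^*\fL_nW_n \subset \fC_1$. The union of these algebras is dense in $\fC_1$ by the even steps, and the union of the $\fL_n$ is dense in $\fC_2$ by the odd steps. Thus $W\fC_1W^* = \fC_2$.
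\end{proof}

\end{document}
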